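\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmAlph}{Theorem}
\renewcommand{\thethmAlph}{\Alph{thmAlph}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
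\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}

\begin{document}

\title[The $\alpha$-invariant of Fano hypersurfaces]{The $\alpha$-invariant of quartic threefolds and Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14J45, 14J70; Secondary 14B05, 14E08}
\keywords{Fano hypersurfaces, $\alpha$-invariant, log canonical thresholds, polar cycles, birational rigidity}

\begin{abstract}
The $\alpha$-invariant of a smooth hypersurface $X\subset\PP^{n+1}$ of degree $n+1$ lies between $n/(n+1)$ and $1$, and it equals $1$ if $X$ is general and $n\ge5$. We determine it for every smooth $X$ with $n\ge3$: it is the smallest log canonical threshold of a hyperplane section. This establishes a conjecture of Tian for all smooth Fano hypersurfaces.

In particular, a general quartic threefold and a general quintic fourfold have $\alpha$-invariant $1$, as conjectured by Cheltsov, Park and Won, and products of such varieties are birationally superrigid.
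\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X\subset\PP^{n+1}$ be a smooth complex hypersurface of degree $n+1$, where $n\ge3$. The hyperplane class $H=-K_X$ generates the Picard group. For $m\ge1$, set
\[
\alpha_m(X)=\min\{m\cdot\lct(X,D)\mid D\in|mH|\},
\qquad
\alpha(X)=\inf_{m\ge1}\alpha_m(X).
\]
The number $\alpha(X)$ is Tian's $\alpha$-invariant \cite{Ti87}, \cite[Appendix~A]{CS}, also called the global log canonical threshold. It involves divisors of all degrees, while $\alpha_1(X)$ can be read off from the tangent hyperplane sections. This leads to three questions.
\begin{description}[leftmargin=2em,itemsep=.3\baselineskip,topsep=.5\baselineskip]
\item[(Stabilisation)] Is $\alpha(X)=\alpha_1(X)$?
\item[(Support)] Which prime divisors can make a $\QQ$-divisor $\Delta\sim_\QQ H$ fail to be log canonical?
\item[(Generic value)] Is $\alpha(X)=1$ for general $X$?
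\end{description}

Tian conjectured that $\alpha=\alpha_1$ for every projectively normal polarised manifold (\cite[Conjecture~5.4]{Ti12}, see \cite[Conjecture~1.1]{ACS}). This holds for surfaces in $\PP^3$ of degree at most $4$, but fails for general surfaces of degree at least $8$ \cite{Ch08,ACS}. For other polarised surfaces the sequence $\alpha_m$ need not even stabilise \cite{Jin}. For $X$ as above, Cheltsov \cite{Ch01} proved that $\alpha(X)\ge n/(n+1)$, and Pukhlikov \cite{Pu05} proved that $\alpha(X)=1$ if $X$ is general and $n\ge5$. Cheltsov, Park and Won \cite[Section~1]{CPW14} conjectured the same for general quartic threefolds and quintic fourfolds, and obtained the lower bounds $7/9$ and $5/6$. To our knowledge these bounds have not been improved.

The first theorem (Theorem~\ref{thm:prime} and Corollary~\ref{cor:alpha}) answers the first two questions, with no generality assumption.

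\begin{thmAlph}\label{thm:A}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $n+1$, where $n\ge3$. Every prime divisor $D\in|kH|$ with $k\ge2$ satisfies $\lct(X,D)\ge1/k$. Consequently $\alpha(X)=\alpha_1(X)$.
\end{thmAlph}

Hypersurfaces of degree at most $n$, polarised by $H$, have $\alpha=\alpha_1=1$ by \cite{Ch01}. Hence Tian's conjecture holds for every smooth Fano hypersurface. The second theorem (Theorem~\ref{thm:general}) answers the third question in the two remaining dimensions.

\begin{thmAlph}\label{thm:B}
A general quartic threefold and a general quintic fourfold have $\alpha$-invariant $1$.
\end{thmAlph}

By a theorem of Pukhlikov, it follows that products of general quartic threefolds and quintic fourfolds are birationally superrigid; see Corollary~\ref{cor:products}.

The proof of Theorem~\ref{thm:A} uses that a prime divisor is reduced. Differentiating its equation along vector fields tangent to $X$ therefore produces cycles of codimension two, whose degrees bound the singularities of $D$ along curves and surfaces. We combine these bounds with several known techniques. The residual curves in Lemma~\ref{lem:mult} come from Pukhlikov \cite{Pu02}, and the facts on polar curves come from Teissier \cite{Te}. The comparison of Nadel vanishing with a lattice point count follows Zhuang \cite{Zh}. Projecting a cycle of codimension two to $\PP^{n-1}$ is the method used for mobile linear systems by Pukhlikov \cite{Pu02} and de Fernex--Ein--Musta\c{t}\u{a} \cite{dFEM03}.

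Section~\ref{sec:background} collects general facts on log canonical thresholds and ends with a summary of the known values of $\alpha(X)$. In Section~\ref{sec:polar} we prove the bounds on polar cycles. In Section~\ref{sec:high} we show that a counterexample to Theorem~\ref{thm:A} must be very singular along a curve, and we exclude this for $n\ge6$. Degrees $4$, $5$ and $6$ are treated in Section~\ref{sec:low} by means of the discriminant of a general projection. Section~\ref{sec:general} contains Theorem~\ref{thm:B} and the applications, and Section~\ref{sec:examples} gives examples.

\medskip
\noindent\textbf{Notation.}
The ground field is $\CC$. We write $d=n+1$ and $X=\{F=0\}$. The embedded tangent hyperplane at $p$ is $T_pX$, and $T_p=X\cap T_pX$. For a form $G$ and a vector $o\in\CC^{n+2}$, we write $G_o=\partial_oG=\sum o_i\partial_iG$. The forms $F_o$ have no common zero, so the Gauss map of $X$ is finite. For a vector $w$ with nonnegative entries, $|w|$ is the sum of the entries. The set $\NN$ contains $0$.

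\section{Background results}\label{sec:background}

Let $\Theta$ be an effective $\QQ$-divisor on a smooth variety $M$, with multiplier ideal $\JJ(\Theta)$. We denote the zero locus of $\JJ(\Theta)$ by $\Nklt(M,\Theta)$, and put
\[
\col_x(\Theta)=\dim_\CC\OO_{M,x}/\JJ(\Theta)_x .
\]
We use the following facts from \cite[Chapter~9]{Laz} without comment. First, $\lct_x(\Theta)\ge1/\mult_x\Theta$. Second, $\lct_x(\Theta)$ cannot increase under restriction to a smooth subvariety through $x$ not contained in the support of $\Theta$. Third, multiplier ideals commute with restriction to a general hyperplane section.

\begin{lemma}\label{lem:nadel}
Suppose that $M$ is projective and that $L$ is a line bundle with $L-K_M-\Theta$ ample. If $x$ is an isolated point of $\Nklt(M,\Theta)$, then $\col_x(\Theta)\le h^0(M,L)$.

In particular, if $M=\PP^N$, every irreducible component of $\Nklt(M,\Theta)$ has codimension at most $\deg\Theta$.
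\end{lemma}

\begin{proof}
Nadel vanishing gives $H^1(M,L\otimes\JJ(\Theta))=0$. Hence $H^0(M,L)$ surjects onto $H^0(M,L\otimes\OO_M/\JJ(\Theta))$, which has $\OO_{M,x}/\JJ(\Theta)_x$ as a direct summand. If a component in $\PP^N$ had codimension $j>\deg\Theta$, then restricting to a general $\PP^j$ and taking $L=\OO(-1)$ would give $1\le0$.
\end{proof}

Lower bounds for the colength come from degeneration to monomial ideals, as in \cite{dFEM04,Zh}. We need a version that also keeps track of the multiplicity.

\begin{lemma}\label{lem:weights}
Let $r=\dim M$, and let $E$ be a prime divisor over $M$ whose centre is a point $x$ of the support of $\Theta$. Let $A$ be the log discrepancy of $E$ with respect to $M$, divided by $\ord_E\Theta$. Then there is $w\in\RR^r_{\ge0}$ such that
\[
|w|=A,\qquad \max_iw_i\ge\frac1{\mult_x\Theta},
\]
and such that, for every rational $t>0$,
\[
\col_x(t\Theta)\ge\#\{u\in\NN^r\mid w\cdot u\le t-A\}.
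\]
\end{lemma}

\begin{proof}
Put $v=\ord_E/\ord_E\Theta$ and fix local coordinates at $x$. For a nonzero $g\in\OO_{M,x}$, let $\ini(g)\in\NN^r$ be the exponent of the lexicographically first monomial among those of lowest degree in $g$. Then $\ini(gh)=\ini(g)+\ini(h)$ and $|\ini(g)|=\mult_xg$.

For $s>0$, the ideal $\mathfrak a_s=\{g\mid v(g)\ge s\}$ has finite colength and $\lct(\mathfrak a_s)\le A/s$. Its initial ideal is a flat limit of ideals isomorphic to it, so $\lct(\ini\mathfrak a_s)\le A/s$ by semicontinuity \cite{DK}. By Howald's formula \cite{Ho}, there is $w^{(s)}\in\RR^r_{\ge0}$ with $|w^{(s)}|=A$ and $w^{(s)}\cdot\ini(g)\ge s$ for all nonzero $g\in\mathfrak a_s$. Let $w$ be a limit point of the $w^{(s)}$ as $s\to\infty$. If $v(g)>0$, then $g^{\lceil s/v(g)\rceil}\in\mathfrak a_s$. Passing to the limit, we obtain
\[
w\cdot\ini(g)\ge v(g)\qquad\text{for all }g\ne0.
\]
Applied to a local equation of a multiple of $\Theta$, this gives $1\le\mult_x\Theta\cdot\max w_i$.

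Every nonzero $g\in\JJ(t\Theta)_x$ satisfies $v(g)>t-A$, and hence $w\cdot\ini(g)>t-A$. So the monomials whose exponents satisfy $w\cdot u\le t-A$ are linearly independent modulo $\JJ(t\Theta)_x$.
\end{proof}

\begin{lemma}\label{lem:count}
Let $r\ge2$ and $w\in\RR^r_{\ge0}$.
\begin{enumerate}
\item At least $r+3$ vectors $u\in\NN^r$ satisfy $w\cdot u\le2|w|/r$.
\item At least $\frac1{r+2}\binom{2r+2}{r+1}$ vectors $u\in\NN^r$ satisfy $w\cdot u\le|w|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $|w|=r$ and $w_1\le\dots\le w_r$. Let $e_i$ be the unit vectors. Let $a$ be the number of $w_i\le1$, and let $b$ be the number of $w_i>2$. If $b=0$, take $0,e_1,\dots,e_r,2e_1,e_1+e_2$. If $b\ge1$, then $r=|w|>2b+(r-a-b)$, so $a\ge b+1$. The vector $0$, the $e_i$ with $i\le r-b$ and the $e_i+e_j$ with $i\le j\le a$ then give at least
\[
1+(r-b)+\binom{b+2}{2}\ge r+3
\]
solutions.

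(2) Now order the entries so that $w_1\ge\dots\ge w_r$. If $u_1+\dots+u_j\le j$ for all $j$, then $w\cdot u\le|w|$ by Abel summation. Such vectors $u$ are counted by the Catalan number in the statement.
\end{proof}

The next lemma compares a polynomial with its discriminant. Estimates of this kind in terms of clusters of roots were developed in \cite{PS}.

\begin{lemma}\label{lem:disc}
Let $f(z,s)$ be a Weierstrass polynomial of degree $m$ in the variable $z$, with nonzero discriminant $\delta(s)$. Let $c,\gamma>0$ satisfy
\begin{equation}\label{eq:cluster}
1-cj+\gamma j(j-1)\ge0\qquad\text{for }j=1,\dots,m.
\end{equation}
If $\lct_0(\delta)\ge\gamma$, then $\lct_0(f)\ge c$.
\end{lemma}

\begin{proof}
For $(z,s)$ near the origin, order the roots $a_j$ of $f(\cdot,s)$ so that the distances $r_j=|z-a_j|$ satisfy $r_1\le\dots\le r_m\le r_{m+1}:=1$. Since $|a_i-a_j|\le2r_j$ for $i<j$, we have $|\delta|\le\prod_j(2r_j)^{2(j-1)}$. Therefore, for a constant $K$,
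\[
r_1|f|^{-c}|\delta|^{\gamma}
\le Kr_1\prod_{j=1}^m r_j^{2\gamma(j-1)-c}
=K\prod_{j=1}^m\Bigl(\frac{r_j}{r_{j+1}}\Bigr)^{1-cj+\gamma j(j-1)}\le K.
\]
For $0<\eta<1$ it follows that
\[
|f|^{-2\eta c}\le K^{2\eta}|\delta|^{-2\eta\gamma}\sum_j|z-a_j|^{-2\eta}.
\]
The integral of the sum over a disc in $z$ is bounded independently of $s$, and $|\delta|^{-2\eta\gamma}$ is locally integrable. Hence $|f|^{-2\eta c}$ is locally integrable.
\end{proof}

Finally, we recall Pukhlikov's bound for cycles of codimension two.

\begin{proposition}[{\cite[Proposition~5]{Pu02}, \cite[Proposition~4.3 and Remark~4.4]{dFEM03}}]\label{prop:puk}
Let $Y$ be an effective cycle of codimension $2$ and class $aH^2$ on a smooth hypersurface of dimension at least $4$. Then $\mult_ZY\le a$ for every subvariety $Z$ of dimension at least $2$.
\end{proposition}

Table~\ref{tab:known} compares the earlier results with those proved below.

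\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}ccccc@{}}
\toprule
&\multicolumn{2}{c}{Every smooth $X$}&\multicolumn{2}{c}{General $X$}\\
$n$&Earlier&Theorem~\ref{thm:A}&Earlier&Theorem~\ref{thm:general}\\
\midrule
$3$&$\alpha\ge3/4$&$\alpha=\alpha_1$&$\alpha\ge7/9$&$\alpha=1$\\
$4$&$\alpha\ge4/5$&$\alpha=\alpha_1$&$\alpha\ge5/6$&$\alpha=1$\\
$\ge5$&$\alpha\ge n/(n+1)$&$\alpha=\alpha_1$&$\alpha=1$&$\alpha=1$\\
\bottomrule
\end{tabular}
\vspace{.5em}
\caption{The $\alpha$-invariant of hypersurfaces of degree $n+1$ in $\PP^{n+1}$. The earlier results are from \cite{Ch01,Pu05,CPW14}.}
\label{tab:known}
\end{table}

\section{Polar cycles}\label{sec:polar}

Until the end of Section~\ref{sec:low}, we fix a prime divisor $D=X\cap\{G=0\}$, where $G$ has degree $k\ge2$. Pukhlikov showed that $D$ has multiplicity at most $k$ along every curve. We need the following refinement.

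\begin{lemma}\label{lem:mult}
If $\mult_pD>k$, then $\mult_CD\le k-1$ for every irreducible curve $C\subset X$ through $p$.
\end{lemma}

\begin{proof}
Suppose instead that $D$ has multiplicity at least $k$ at every point of $C$. Let $o$ be a general vector in the cone over $T_pX$, so that $F(o)\ne0$ and $F_o(p)=0$. For $z$ in the cone over $C$, write
\[
F(z+to)=F(o)\,t\prod_{i=1}^{d-1}(t-t_i).
\]
Then $\prod t_i=\pm F_o(z)/F(o)$, and the symmetric expression $R(z)=\prod_iG(z+t_io)$ is a form of degree $k(d-1)$ in $z$.

Neither $F_o$ nor $R$ vanishes identically on $C$. Indeed, fix a general $z\in C$, so that $T_zX\ne T_pX$, and let $M$ be the linear span of $z$ and $T_pX$. The line joining $z$ and $o$ is a general line through $z$ in $M$. It is not tangent to $X$ at $z$, because $M\not\subset T_zX$. Since $k\ge2$, we have $D\not\subset T_pX$, so $D\cap M$ has codimension $2$ in $M$. The line therefore meets $D$ only at $z$.

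Let $z(\tau)$ be a lift to the cone of a local parametrisation of a branch of $C$. The $t_i$ become Puiseux series in $\tau$ of nonnegative order. Suppose that $\ord t_i>0$. Then $z(\tau)$ and $z(\tau)+t_io$ are two arcs through $z(0)$ on the cone over $X$, which is smooth at $z(0)$. In local coordinates on this cone, all derivatives of $G$ of order less than $k$ vanish along $z(\tau)$. Taylor's formula gives
\[
\ord G(z+t_io)\ge k\ord t_i .
\]
The inequality is strict if $z(0)$ lies over $p$, because the derivatives of order $k$ then vanish at $z(0)$ as well.

Thus $\ord R\ge k\ord F_o$ at every point of the normalisation of $C$. Since $F_o(p)=0$, the inequality is strict at the points over $p$. This is impossible, as $R$ and $F_o^k$ have the same degree.
\end{proof}

Let $g$ be a reduced plane curve germ with Milnor number $\mu(g)$, and let $t$ be a function vanishing at the origin but on no branch of $g$. Teissier's formula \cite[Chapter~II]{Te} for local intersection numbers reads
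\begin{equation}\label{eq:teissier}
i\bigl(g,\Jac(g,t)\bigr)=\mu(g)+i(g,t)-1.
\end{equation}
For $x\in D$, let $S$ be the section of $X$ by a general $\PP^3$ through $x$. The germ of $D\cap S$ at $x$ is a reduced plane curve $\{g=0\}$, and we define
\[
I(x)=\mu(g)+\mult_xD-1 .
\]
By \eqref{eq:teissier}, this is the intersection number of $g$ with a general partial derivative of $g$. Equivalently, it is the order of the discriminant of $g$ in general coordinates. The function $I$ is constructible and vanishes at the smooth points of $D$. We write $I_Z$ for its value at a general point of an irreducible subvariety $Z\subset D$.

The following is a case of Teissier's idealistic Bertini theorem \cite{Te}. We include the short proof.

\begin{lemma}\label{lem:bertini}
Let $f$ be a local equation of $D$ at $x$. Let $\xi$ be a germ of a vector field on $X$ such that $\xi f$ vanishes on no branch of $D$. Then $\mult_x(D\cdot\dv(\xi f))\ge I(x)$.
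\end{lemma}

\begin{proof}
Let $S$ and $g=f|_S$ be as above. The multiplicity in question is the sum of the orders of $\xi f$ along the branches of $\{g=0\}$. The number $I(x)$ is the sum, over the same branches, of the smaller of the orders of the two partial derivatives of $g$. So it suffices to prove that, on each branch, every partial derivative of $f$ has order at least this minimum.

Choose affine linear functions $y=(y_1,y_2)$ and $z=(z_1,\dots,z_{n-2})$ that form local coordinates on $X$ at $x$, in such a way that $S$ is a general member of the family $\{z=By\}$, where $B=(b_{ij})$ is a matrix. Put $g_B(y)=f(y,By)$. Near a general $B$ this family of curves is equisingular. Each branch thus has a parametrisation $y(\tau,B)$ that is holomorphic in $B$ and has constant order $e$ in $\tau$. Differentiating $g_B(y(\tau,B))=0$ gives
\[
\sum_{l=1}^2\frac{\partial g_B}{\partial y_l}\,\frac{\partial y_l}{\partial b_{ij}}
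+y_j\frac{\partial f}{\partial z_i}=0 .
\]
Here $\partial y_l/\partial b_{ij}$ has order at least $e$, and we can choose $j$ so that $y_j$ has order exactly $e$. This proves the claim for $\partial f/\partial z_i$. It then follows for $\partial f/\partial y_l$ by the chain rule.
\end{proof}

A homogeneous vector field $\xi$ on the cone over $X$ descends locally to $X$ after multiplication by a power of a linear form. So Lemma~\ref{lem:bertini} also applies to the cycle $D\cdot\dv(\xi G)$. In particular, let $\ell$ be a general line, spanned by $o_1$ and $o_2$, and take $\xi=F_{o_1}\partial_{o_2}-F_{o_2}\partial_{o_1}$. We obtain the \emph{polar cycle}
\begin{equation}\label{eq:polar}
Y=D\cdot\{F_{o_1}G_{o_2}-F_{o_2}G_{o_1}=0\},\qquad Y\equiv k(k+d-2)H^2 .
\end{equation}
The intersection is proper because $dF$ and $dG$ are linearly independent at the smooth points of $D$.

\begin{proposition}\label{prop:bounds}
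Let $Z\subset D$ be an irreducible subvariety.
\begin{enumerate}
\item If $\dim Z\ge2$, then $I_Z\le k(k+d-2)$.
\item If $\dim Z=n-2$, then $I_Z\deg Z\le dk(k-1)$.
\item If $\dim Z=1$, then $I_Z\le dk(k-1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $n\ge4$, part (1) follows from Lemma~\ref{lem:bertini} and Proposition~\ref{prop:puk}, applied to $Y$. For $n=3$ it only concerns $Z=D$, for which $I_Z=0$.

For the other parts, let $V$ be an effective $3$-cycle on $X$ with $\dim(V\cap D)\le2$ and $\dim(V\cap\Sing D)\le1$. We claim that every irreducible curve $C\subset V\cap D$ satisfies
\begin{equation}\label{eq:claim}
I_C\deg C\le k(k-1)\deg V .
\end{equation}
Let $o$ be a general vector. The set $V\cap D\cap\{F_o=G_o=0\}$ is finite. Indeed, at a smooth point of $D$ the two equations impose independent conditions on $o$, and $\{F_o=0\}$ contains no component of $V\cap\Sing D$. The corresponding intersection number is $k(k-1)(d-1)\deg V$.

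By Bertini's theorem, $\{F_o=0\}$ meets $C$ in $(d-1)\deg C$ distinct points, and $I=I_C$ at each of them. At such a point $x$, choose $o'$ with $F_{o'}(x)\ne0$. The vector field
\[
\xi=\partial_o-\frac{F_o}{F_{o'}}\,\partial_{o'}
\]
is tangent to the cone over $X$, and $\xi G\equiv G_o$ modulo $F_o$. So the local intersection number at $x$ equals that of $D\cdot\dv(\xi G)$ with the $2$-cycle $V\cdot\{F_o=0\}$. By Lemma~\ref{lem:bertini} it is at least $I_C$. Summing over these points proves \eqref{eq:claim}.

For (2), let $V$ be a general three-dimensional linear section of $X$, and let $C=Z\cap V$. For $n=3$ this also proves (3).

For $n\ge4$ and a curve $Z$, let $V$ be the intersection of $X$ with the join of $Z$ and a general plane. Then $Z\subset V$ and $\deg V\le d\deg Z$. A point $x\notin Z$ lies on the join only if the plane meets the cone over $Z$ with vertex $x$. This is a condition of codimension at least $n-3$ on the plane. Hence $\dim(V\cap D)\le2$ and $\dim(V\cap\Sing D)\le1$, and (3) follows from \eqref{eq:claim}.
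\end{proof}

\section{High degree hypersurfaces}\label{sec:high}

Put $\Delta=\frac1kD$. In this section and the next we assume, for a contradiction, that
\begin{equation}\label{eq:assumption}
(X,\Delta)\text{ is not log canonical at a point }p.
\end{equation}
Then $\mult_pD>k$, so Lemma~\ref{lem:mult} applies. For an irreducible subvariety $Z\subset D$, let $\lambda(Z)$ be the log canonical threshold of $\Delta$ at a general point of $Z$.

\begin{lemma}\label{lem:lambda}
Let $Z\subset D$ be an irreducible subvariety through $p$. Then
\[
\lambda(Z)\ge\frac k{k-1}+\frac{k-2}{(n+1)(k-1)}\quad\text{if }\dim Z=1,
\]
and
\[
\lambda(Z)\ge\lambda_2:=\frac k{k-1}+\frac{k-2}{k+n-1}\quad\text{if }\dim Z\ge2.
\]
\end{lemma}

\begin{proof}
Put $N=dk(k-1)$ in the first case and $N=k(k+d-2)$ in the second. Restrict $D$ to a general surface section through a general point of $Z$. In general coordinates we get a Weierstrass polynomial $g$ of degree $\mult_ZD$, which is at most $k-1$ by Lemma~\ref{lem:mult}. Its discriminant has order $I_Z\le N$ by Proposition~\ref{prop:bounds}.

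Since $N\ge k(k-1)$, the function $j\mapsto\frac1j+\frac{j-1}N$ is nonincreasing on $\{1,\dots,k-1\}$. So \eqref{eq:cluster} holds for $\gamma=\frac1N$ and $c=\frac1{k-1}+\frac{k-2}N$. Lemma~\ref{lem:disc} gives $\lambda(Z)\ge k\lct(g)\ge kc$, which is the assertion.
\end{proof}

In particular, $p$ is an isolated point of $\Nklt(X,\Delta)$. The next result shows that it ceases to be isolated when $\Delta$ is increased slightly.

\begin{proposition}\label{prop:curve}
There is an irreducible curve $C\subset D$ through $p$ with $\lambda(C)<1+\frac2n$. Moreover, $k\ge n$.
\end{proposition}

\begin{proof}
By \eqref{eq:assumption}, there is a divisor $E$ over $X$ whose centre contains $p$ and for which the number $A$ of Lemma~\ref{lem:weights}, computed for $\Delta$, is less than $1$. Its centre is $\{p\}$, since $p$ is isolated in $\Nklt(X,\Delta)$. Put $t=(1+\frac2n)A$. Lemmas~\ref{lem:weights} and~\ref{lem:count}(1) give
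\[
\col_p(t\Delta)\ge n+3>h^0(X,H).
\]
On the other hand, $H-K_X-t\Delta\sim_\QQ(2-t)H$ is ample. By Lemma~\ref{lem:nadel}, the point $p$ is not isolated in $\Nklt(X,t\Delta)$. This locus therefore contains a curve $C$ through $p$, and $\lambda(C)\le t<1+\frac2n$.

Lemma~\ref{lem:lambda} now gives
\[
\frac{n+k-1}{(n+1)(k-1)}<\frac2n,
\]
that is, $k-1>n^2/(n+2)>n-2$.
\end{proof}

\begin{proposition}\label{prop:high}
Assumption \eqref{eq:assumption} cannot hold if $n\ge6$.
\end{proposition}

\begin{proof}
Let $C$ be as in Proposition~\ref{prop:curve}, and put
\[
A=\lambda(C),\qquad t=2A-\frac k{k-1}.
\]
Then $A\le t$ by Lemma~\ref{lem:lambda}, and $t<1+\frac4n<2$. We claim that $t<\lambda_2$. With $a=k-1$, it suffices to check that
\[
\frac2a+\frac{a-1}{a+n}\ge\frac4n,
\qquad\text{or equivalently}\qquad
(n-4)a^2-3na+2n^2\ge0.
\]
This holds because the discriminant $n^2(41-8n)$ is negative.

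A component of $\Nklt(X,t\Delta)$ through a general point of $C$ contains $C$, and hence $p$. As $t<\lambda_2$, Lemma~\ref{lem:lambda} shows that this component is $C$ itself. Let $X'$ be a general hyperplane section of $X$, let $\Theta=\Delta|_{X'}$, and let $x\in C\cap X'$. Then $x$ is an isolated point of $\Nklt(X',t\Theta)$, and
\[
\lct_x(\Theta)=A,\qquad \mult_x\Theta\le\frac{k-1}k .
\]
A divisor computing $\lct_x(\Theta)$ thus has centre $\{x\}$. Lemma~\ref{lem:weights} gives a vector $w\in\RR_{\ge0}^{n-1}$ with $|w|=A$, one entry of which is at least $\frac k{k-1}$. The other $n-2$ entries have sum at most $A-\frac k{k-1}=t-A$. Applying Lemma~\ref{lem:count}(2) to them, we find
\[
\col_x(t\Theta)\ge\frac1n\binom{2n-2}{n-1}.
\]
Since $K_{X'}=0$ and $t<2$, Lemma~\ref{lem:nadel} gives
\[
\col_x(t\Theta)\le h^0(X',\OO_{X'}(2))=\binom{n+2}2 .
\]
For $n=6$ the two bounds are $42$ and $28$. When $n$ increases by one, the first more than doubles and the second does not. This is a contradiction for all $n\ge6$.
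\end{proof}

\section{Low degree hypersurfaces}\label{sec:low}

It remains to treat $n\in\{3,4,5\}$. We keep assumption \eqref{eq:assumption}, so $k\ge n$ by Proposition~\ref{prop:curve}.

\subsection{The discriminant}

Let $\ell$ be a general line, and let $\pi\colon\PP^{n+1}\smallsetminus\ell\to\PP^{n-1}$ be the projection from $\ell$. The line $\ell$ is disjoint from $D$, so $\pi|_D$ is finite. With $Y$ as in \eqref{eq:polar}, put
\[
B=\pi_*Y,\qquad \kappa=2k(2k-1).
\]
Then $B$ is a divisor of degree $dk(k+n-1)$ on $\PP^{n-1}$. Since $k\ge n$, we have
\begin{equation}\label{eq:degree}
\frac{\deg B}\kappa=\frac{d(k+n-1)}{4k-2}\le\frac d2 .
\end{equation}

\begin{lemma}\label{lem:nonlc}
The pair $(\PP^{n-1},\frac1\kappa B)$ fails to be log canonical along a nonempty subvariety of codimension less than $d/2$.
\end{lemma}

\begin{proof}
The map $\pi|_X$ is smooth at $p$. Choose local coordinates $(z,s)$ in which it is given by $s$, and let $f(z,s)$ be a Weierstrass polynomial defining $D$. The vector field used in \eqref{eq:polar} is tangent to the fibres and nonzero at $p$. So $Y=\dv(f)\cdot\dv(\partial f/\partial z)$ near $p$. The pushforward of this germ is the divisor of the discriminant $\delta$ of $f$. Hence $\dv(\delta)\le B$ near $\pi(p)$.

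Condition \eqref{eq:cluster} holds for $c=1/k$ and $\gamma=1/\kappa$, since for every integer $j$
\[
\kappa\Bigl(1-\frac jk+\frac{j(j-1)}\kappa\Bigr)=(j-2k)(j-2k+1)\ge0 .
\]
As $\lct_p(f)<1/k$, Lemma~\ref{lem:disc} gives $\lct_{\pi(p)}(B)<1/\kappa$. So $\Nklt(\PP^{n-1},\frac\eta\kappa B)$ is nonempty for some rational $\eta<1$. By Lemma~\ref{lem:nadel} and \eqref{eq:degree}, its components have codimension less than $d/2$.
\end{proof}

Let $B_0$ be the restriction of $B$ to a general plane in $\PP^{n-1}$; for $n=3$ we take $B_0=B$. Since $d\le6$, the subvariety in Lemma~\ref{lem:nonlc} meets this plane. Hence
\begin{equation}\label{eq:theta}
\Theta:=\tfrac1\kappa B_0\ \text{ is not log canonical.}
\end{equation}
The plane is the image of a four-dimensional linear space $P\supset\ell$, and the flag $\ell\subset P$ is general.

Fix an algebraic Whitney stratification of $X$ with irreducible strata, such that $D$ and $\Sing D$ are unions of strata and $I$ is constant on each stratum in $D$. The singular locus of the surface $D\cap P$ is $\Sigma\sqcup\Gamma$. Here $\Sigma$ is the finite set cut out by the strata of $\Sing D$ of dimension $n-3$, and $\Gamma$ is the smooth locally closed curve cut out by those of dimension $n-2$.

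\begin{lemma}\label{lem:B}
The multiplicities of $B_0$ satisfy the following.
\begin{enumerate}
\item If $x\in\Sigma$, or if $x$ is a general point of a component of $\Gamma$, then $\mult_{\pi(x)}B_0=I(x)$.
\item If $y\notin\pi(\Sigma)$, then at most two points of $\Gamma$ lie over $y$, and
\[
\mult_yB_0\le kd-1+\sum_{x\in\Gamma,\ \pi(x)=y}\bigl(I(x)-1\bigr).
\]
\end{enumerate}
In particular, the coefficient of a component of $B_0$ is either at most $kd-1$, or equal to $I_Z$ for a component $Z$ of $\Sing D$ of dimension $n-2$.
\end{lemma}

\begin{proof}
Let $\Pi\supset\ell$ be the plane over a point $y$. Let $\Lambda$ be a general three-dimensional space with $\Pi\subset\Lambda\subset P$, so that $\Lambda$ lies over a general line through $y$. Let $t$ be a coordinate on this line vanishing at $y$. The surface $S=X\cap\Lambda$ is smooth at the finitely many points of $D\cap\Pi$. At each of them, if $g$ is a local equation of $D\cap S$, the second equation in \eqref{eq:polar} restricts on $S$ to a unit times $\Jac(g,t)$, modulo $g$. The projection formula and \eqref{eq:teissier} give
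\begin{equation}\label{eq:multB}
\mult_yB_0=\sum_{x\in D\cap\Pi}\bigl(\mu_x(D\cap\Lambda)+i_x-1\bigr),
\qquad\sum_{x\in D\cap\Pi}i_x=kd,
\end{equation}
where $i_x$ is the local intersection number of $D$ and $\Pi$.

(1) For a stratum $Z$, the triples $(x,\ell,P)$ with $x\in Z\cap P$ and $\ell\subset P$ form an irreducible variety. In both cases of the statement our triple is a general one, so $\Pi\subset\Lambda$ is a general flag through $x$. By Bertini's theorem, $\Pi$ meets $D$ transversally at smooth points away from $x$, and these contribute $0$ to \eqref{eq:multB}. At $x$ we have $i_x=\mult_xD$, and the contribution is $I(x)$.

(2) The general line $\ell\subset P\cong\PP^4$ has the following three properties.
\begin{itemize}
\item It lies in no tangent plane at a smooth point of $D\cap P$, since the lines in such planes form a family of dimension at most $4<6$.
\item It meets no tangent line of $\Gamma$, since these lines sweep out at most a surface.
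\item No plane through $\ell$ contains three points of $\Gamma$, since a general projection of a curve to $\PP^2$ identifies at most two points at a time.
\end{itemize}
By the first property, $\Lambda$ is transverse to $D\cap P$ at its smooth points in $\Pi$, and the Milnor number there is $0$. By the second, $\Lambda$ is transverse to $\Gamma$ at each $x\in\Gamma\cap\Pi$. Transverse slices to a Whitney stratum all have the same embedded topological type. So $\mu_x(D\cap\Lambda)=I(x)-\mult_xD+1\le I(x)-1$. Now (2) follows from \eqref{eq:multB}.

For the last statement, apply (1) or (2) at a general point of the component.
\end{proof}

\subsection{Degree four}

\begin{proposition}\label{prop:three}
Assumption \eqref{eq:assumption} cannot hold if $n=3$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:nonlc}, some component of $B$ has coefficient greater than $\kappa$. By Lemma~\ref{lem:B} and Proposition~\ref{prop:bounds}(2), every coefficient is at most
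\[
\max\{4k-1,\ 4k(k-1)\}<4k^2-2k=\kappa.\qedhere
\]
\end{proof}

\subsection{Degree five}

\begin{proposition}\label{prop:four}
Assumption \eqref{eq:assumption} cannot hold if $n=4$.
\end{proposition}

\begin{proof}
Here $k\ge4$. Proposition~\ref{prop:bounds} gives $I\le k(k+3)$ on $\Gamma$ and $I\le5k(k-1)$ on $\Sigma$. By Lemma~\ref{lem:B}, the coefficients of $B_0$ are at most
\[
\max\{5k-1,\ k(k+3)\}\le\kappa/2,
\]
and its multiplicity at any point is at most
\[
\max\{5k(k-1),\ 2k^2+11k-3\}\le4\kappa/3 .
\]
For the second entry, the last inequality reads $10k^2-41k+9\ge0$, which holds for $k\ge4$. So $\Theta$ has coefficients at most $1/2$ and multiplicities at most $4/3$. Its degree is at most $5/2$ by \eqref{eq:degree}.

By \eqref{eq:theta}, there is a divisor over $\PP^2$ for which the number $A$ of Lemma~\ref{lem:weights}, computed for $\Theta$, is less than $1$. The divisor $2A\Theta$ has coefficients less than $1$, so $\Nklt(\PP^2,2A\Theta)$ is finite and the centre is a point $y$. As $\deg(2A\Theta)<5$, Lemma~\ref{lem:nadel} gives
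\[
\col_y(2A\Theta)\le h^0(\PP^2,\OO(2))=6 .
\]
Lemma~\ref{lem:weights} gives weights with $w_1+w_2=A$ and $w_1\ge3/4$, so that $w_2<A/4$. The seven vectors $(1,0)$, $(1,1)$ and $(0,j)$ with $0\le j\le4$ all have weight at most $A$. Hence $\col_y(2A\Theta)\ge7$, a contradiction.
\end{proof}

\subsection{Degree six}

\begin{proposition}\label{prop:five}
Assumption \eqref{eq:assumption} cannot hold if $n=5$.
\end{proposition}

\begin{proof}
Here $k\ge5$. By the Lefschetz hyperplane theorem, every threefold in $X$ has degree divisible by $6$. So Proposition~\ref{prop:bounds} gives $I\le k(k-1)$ on $\Gamma$ and $I\le k(k+4)$ on $\Sigma$. By Lemma~\ref{lem:B}, the multiplicity of $B_0$ at any point is at most
\[
\max\{k(k+4),\ 2k^2+4k-3\}\le\kappa .
\]
Thus $\Theta$ has multiplicity at most $1$ everywhere and is log canonical. This contradicts \eqref{eq:theta}.
\end{proof}

Propositions~\ref{prop:high}, \ref{prop:three}, \ref{prop:four} and~\ref{prop:five} cover all $n\ge3$, so we have proved the following.

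\begin{theorem}\label{thm:prime}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $n+1$, where $n\ge3$, and let $D\in|kH|$ be a prime divisor with $k\ge2$. Then $(X,\frac1kD)$ is log canonical.
\end{theorem}

\section{General hypersurfaces}\label{sec:general}

We first complete the proof of Theorem~\ref{thm:A}. The second assertion below is an analogue of a theorem of Cheltsov, Park and Won on cubic surfaces \cite{CPW16}.

\begin{corollary}\label{cor:alpha}
Let $X$ be as in Theorem~\ref{thm:prime}. For every $m\ge1$,
\[
\alpha(X)=\alpha_m(X)=\min_{p\in X}\lct_p(X,T_p).
\]
If an effective $\QQ$-divisor $\Delta\sim_\QQ H$ is not log canonical at $p$, then its support contains $T_p$, and $(X,T_p)$ is not log canonical at $p$.
\end{corollary}

\begin{proof}
Write $\Delta$ as a convex combination, with positive coefficients, of divisors $\frac1{k_i}D_i$, where $D_i\in|k_iH|$ is prime. Then
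\[
\lct_p(\Delta)\ge\min_ik_i\lct_p(D_i).
\]
The terms with $k_i\ge2$ are at least $1$ by Theorem~\ref{thm:prime}. So are the terms with $k_i=1$ and $D_i\ne T_p$, since such a $D_i$ is smooth at $p$ or does not contain $p$. Both assertions follow, because $\lct_p(X,T_p)\le1$ and $\alpha(X)\le\alpha_m(X)\le\alpha_1(X)$.
\end{proof}

For a general $X$ it remains to examine all hyperplane sections at once. This was done in \cite[Section~2.1]{CPW14} by an incidence estimate, which we recall.

\begin{theorem}\label{thm:general}
A general hypersurface $X\subset\PP^{n+1}$ of degree $n+1$, where $n\ge3$, satisfies $\alpha(X)=1$.
\end{theorem}

\begin{proof}
In affine coordinates on $T_pX$ centred at $p$, the section $T_p$ has an equation $q_2+q_3+\cdots$, where $q_i$ is a form of degree $i$ in $n$ variables. The same function is a local equation of $T_p$ on $X$, if we use the same coordinates there.

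If $q_2$ has rank at least $2$, a general surface section meets $T_p$ in a node, so $(X,T_p)$ is log canonical at $p$. Suppose that $n=3$, that $q_2=x^2$ has rank $1$, and that the binary cubic $q_3|_{x=0}$ has distinct roots. Then $T_p$ has a Du Val singularity of type $D_4$ at $p$, and the pair is again log canonical. Call $p$ \emph{bad} if neither case applies.

Fix $p$ and the tangent hyperplane. The forms $q_2$ and $q_3$ are then arbitrary. Being bad is a condition of codimension $\binom n2>n$ if $n\ge4$, and of codimension $4$ if $n=3$. By homogeneity, the pairs $(X,p)$ with $p$ bad have codimension greater than $n$ in the family of all smooth pointed hypersurfaces. Hence a general $X$ has no bad point, and Corollary~\ref{cor:alpha} gives $\alpha(X)=1$.
\end{proof}

\begin{corollary}\label{cor:products}
For $i=1,\dots,r$, let $X_i\subset\PP^{n_i+1}$ be a smooth hypersurface of degree $n_i+1\ge4$ such that $(X_i,T)$ is log canonical for every hyperplane section $T$. Then $X_1\times\dots\times X_r$ is birationally superrigid in the sense of \cite{Pu05}. This applies in particular to products of general quartic threefolds and quintic fourfolds.
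\end{corollary}

\begin{proof}
By \cite[Theorem~1]{Pu05}, a product of smooth Fano varieties $V$ of dimension at least $3$, each with Picard group generated by $K_V$, is birationally superrigid if every factor satisfies two conditions:
\begin{itemize}
\item[(L)] $(V,\frac1mD)$ is log canonical for every $m\ge1$ and every $D\in|-mK_V|$;
\item[(M)] $(V,\frac1mD)$ is canonical for a general member $D$ of any mobile subsystem of $|-mK_V|$.
\end{itemize}
Condition (M) holds for each $X_i$ by \cite{IM,dFEM03,dF}. Condition (L) holds by Corollary~\ref{cor:alpha}.
\end{proof}

\begin{remark}
The values of $\alpha_1$ on smooth quartic threefolds are listed in \cite[Section~2.1]{CPW14}. They form a finite set, whose two smallest elements are $3/4$ and $29/36$ and whose two largest are $41/42$ and $1$. By Theorem~\ref{thm:A}, this is also the set of values of $\alpha$.
\end{remark}

\section{Singular prime divisors: Examples}\label{sec:examples}

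The first example shows that Theorem~\ref{thm:prime} does not follow from a bound on multiplicities at points.

\begin{example}
Let $q$ be a general quadric in $x_1,\dots,x_n$, and let $h$ be a general form of degree $n+1$ in $x_1,\dots,x_{n+1}$. Put
\[
G=x_0x_{n+1}+q,\qquad F=x_0^{n-1}G+h .
\]
By Bertini's theorem, $X$ is smooth and $D=X\cap\{G=0\}$ is prime. Near $p=[1:0:\dots:0]$, the divisor $D$ is cut out on $X$ by $h$, so it has an ordinary singular point of multiplicity $n+1$. Thus $\frac12D$ has multiplicity $(n+1)/2$ and log canonical threshold $2n/(n+1)$ at $p$.
\end{example}

The second shows that for $n=3,4$, curves as singular as the one in Proposition~\ref{prop:curve} do occur on prime divisors. This is why Section~\ref{sec:low} returns to the point $p$.

\begin{example}
Use coordinates $x,y,u_1,\dots,u_{n-2},s,t$ on $\PP^{n+1}$, and put
\[
F=xf+yg+h(u_1,\dots,u_{n-2}),\qquad G=x^k+y^{k-1}s,
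\]
where $f$ and $g$ are general of degree $n$, and $h$ is general of degree $n+1$. Again $X$ is smooth and $D=X\cap\{G=0\}$ is prime. At a general point of the line $L=\{x=y=u_1=\dots=u_{n-2}=0\}$, the functions $x,u_1,\dots,u_{n-2}$ are coordinates on $X$ transverse to $L$. Give them the weights $(n+1,1,\dots,1)$. Then $y$ has weight at least $n+1$, and so
\[
\lambda(L)\le\frac{k}{k-1}\cdot\frac{2n-1}{n+1}.
\]
This is less than $1+\frac2n$ when $n=3$ and $k\ge5$, and when $n=4$ and $k\ge16$.
\end{example}

\begin{remark}
Pukhlikov's result for general $X$ with $n\ge5$ is stronger than $\alpha(X)=1$: he shows that every pair $(X,\frac1mD)$ with $D\in|mH|$ is canonical. He conjectured the same for $n=3,4$ \cite[Conjecture~2]{Pu05}. Theorem~\ref{thm:B} gives only log canonicity in these dimensions. This suffices for Corollary~\ref{cor:products}, but we do not prove the canonical version.
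\end{remark}

\begin{thebibliography}{dFEM04}

\bibitem[ACS]{ACS} H.~Ahmadinezhad, I.~Cheltsov and J.~Schicho, \emph{On a conjecture of Tian}, Math. Z. \textbf{288} (2018), 217--241.

\bibitem[Ch01]{Ch01} I.~Cheltsov, \emph{Log canonical thresholds on hypersurfaces}, Sb. Math. \textbf{192} (2001), 1241--1257.

\bibitem[Ch08]{Ch08} I.~Cheltsov, \emph{Log canonical thresholds of del Pezzo surfaces}, Geom. Funct. Anal. \textbf{18} (2008), 1118--1144.

\bibitem[CPW14]{CPW14} I.~Cheltsov, J.~Park and J.~Won, \emph{Log canonical thresholds of certain Fano hypersurfaces}, Math. Z. \textbf{276} (2014), 51--79; arXiv:0706.0751.

\bibitem[CPW16]{CPW16} I.~Cheltsov, J.~Park and J.~Won, \emph{Affine cones over smooth cubic surfaces}, J. Eur. Math. Soc. \textbf{18} (2016), 1537--1564.

\bibitem[CS]{CS} I.~Cheltsov and C.~Shramov, \emph{Log canonical thresholds of smooth Fano threefolds}, with an appendix by J.-P.~Demailly, Russian Math. Surveys \textbf{63} (2008), 859--958.

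\bibitem[dF]{dF} T.~de Fernex, \emph{Birationally rigid hypersurfaces}, Invent. Math. \textbf{192} (2013), 533--566; erratum, \textbf{203} (2016), 675--680.

\bibitem[dFEM03]{dFEM03} T.~de Fernex, L.~Ein and M.~Musta\c{t}\u{a}, \emph{Bounds for log canonical thresholds with applications to birational rigidity}, Math. Res. Lett. \textbf{10} (2003), 219--236.

\bibitem[dFEM04]{dFEM04} T.~de Fernex, L.~Ein and M.~Musta\c{t}\u{a}, \emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. \textbf{13} (2004), 603--615.

\bibitem[DK]{DK} J.-P.~Demailly and J.~Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001), 525--556.

\bibitem[Ho]{Ho} J.~Howald, \emph{Multiplier ideals of monomial ideals}, Trans. Amer. Math. Soc. \textbf{353} (2001), 2665--2671.

\bibitem[IM]{IM} V.~A.~Iskovskikh and Yu.~I.~Manin, \emph{Three-dimensional quartics and counterexamples to the L\"uroth problem}, Mat. Sb. \textbf{86} (1971), 140--166.

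\bibitem[Jin]{Jin} C.~Jin, \emph{A counterexample to Tian's stabilization conjecture}, arXiv:2412.02683.

\bibitem[Laz]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[PS]{PS} D.~H.~Phong and J.~Sturm, \emph{Algebraic estimates, stability of local zeta functions, and uniform estimates for distribution functions}, Ann. of Math. \textbf{152} (2000), 277--329.

\bibitem[Pu02]{Pu02} A.~V.~Pukhlikov, \emph{Birationally rigid Fano hypersurfaces}, Izv. Math. \textbf{66} (2002), 1243--1269.

\bibitem[Pu05]{Pu05} A.~V.~Pukhlikov, \emph{Birational geometry of Fano direct products}, Izv. Math. \textbf{69} (2005), 1225--1255.

\bibitem[Te]{Te} B.~Teissier, \emph{Cycles \'evanescents, sections planes et conditions de Whitney}, Ast\'erisque \textbf{7--8} (1973), 285--362.

\bibitem[Ti87]{Ti87} G.~Tian, \emph{On K\"ahler--Einstein metrics on certain K\"ahler manifolds with $C_1(M)>0$}, Invent. Math. \textbf{89} (1987), 225--246.

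\bibitem[Ti12]{Ti12} G.~Tian, \emph{Existence of Einstein metrics on Fano manifolds}, in Metric and differential geometry, Progr. Math. \textbf{297}, Birkh\"auser, 2012, 119--159.

\bibitem[Zh]{Zh} Z.~Zhuang, \emph{Birational superrigidity and K-stability of Fano complete intersections of index $1$}, with an appendix written jointly with C.~Stibitz, Duke Math. J. \textbf{169} (2020), 2205--2229.

\end{thebibliography}

\end{document}
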